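# The mean square of ζ(s) times an arbitrary Dirichlet polynomial of length $T^{6/11-\varepsilon}$

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the Balasubramanian–Conrey–Heath-Brown asymptotic formula for the mean square of $\zeta(\frac12+it)$ times an arbitrary Dirichlet polynomial of length $T^\theta$, for every $\theta<6/11=0.5454\ldots$. The result is unconditional. The best previous range was $\theta<207/389=0.5321\ldots$, due to Pascadi. The main input is a bound for trilinear forms with Kloosterman fractions that has full square-root cancellation in the numerator.

## 1. Introduction

Let $\phi$ be a fixed smooth function supported in $[1,2]$, and let $b_n\ll_\varepsilon n^\varepsilon$ be complex numbers. Put
$$I=\int_{\mathbb R}|\zeta(\tfrac12+it)|^2\Big|\sum_{n\le T^\theta}\frac{b_n}{n^{1/2+it}}\Big|^2\phi\Big(\frac tT\Big)dt,$$
$$I_0=\sum_{m,n\le T^\theta}\frac{b_m\overline{b_n}}{[m,n]}\int_{\mathbb R}\Big(\log\frac{t(m,n)^2}{2\pi mn}+2\gamma_0\Big)\phi\Big(\frac tT\Big)dt,$$
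where $\gamma_0$ is Euler's constant. Balasubramanian, Conrey and Heath-Brown conjectured that $I=I_0+o(T)$ for all $\theta<1$. The following ranges were known.

| Authors | Range |
|---|---|
| Balasubramanian, Conrey, Heath-Brown [BCH] | $\theta<1/2$ |
| Bettin, Chandee, Radziwiłł [BCR] | $\theta<17/33=0.5151\ldots$ |
| Dong, Robles, Zeindler [DRZ] | $\theta<14/27=0.5185\ldots$ |
| Pascadi [P] | $\theta<207/389=0.5321\ldots$ |

As noted in [BCR], the Lindelöf hypothesis directly gives only the upper bound $I\ll T^{1+\varepsilon}$, not an asymptotic formula.

**Theorem 1.** *For fixed $7/13\le\theta<6/11$ and every $\varepsilon>0$,*
$$I=I_0+O\big(T^{\frac12+\frac{11}{12}\theta+\varepsilon}\big).$$
*Consequently $I=I_0+O(T^{1-\delta})$, with $\delta=\delta(\theta)>0$, for every $\theta<\frac6{11}=\frac12+\frac1{22}$.*

The second assertion follows from the first by extending $(b_n)$ by zeros.

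The proof rests on bounds for
$$S=\sum_{a\ge1}\ \sum_{\substack{M\le m<2M,\ N\le n<2N\\(m,n)=1}}\nu_a\alpha_m\beta_n\,e\Big(\pm\frac{a\overline m}{n}\Big),\qquad X=\max(M,N),\quad Y=\min(M,N).$$
Here $M,N\ge1$, $e(x)=e^{2\pi ix}$ and $m\overline m\equiv1\pmod n$. Norms of sequences are $\ell^2$ norms.

**Theorem 2.** *If $\nu$ is supported on $a\le X^{50/303}$, then $S\ll_\varepsilon\|\alpha\|\|\beta\|\|\nu\|X^{1-25/303+\varepsilon}$.*

For $M=N$ and $a\le A\le X^{50/303}$, this saves $X^{25/303}A^{1/2}$ over the trivial bound. For $A\le X^{1/14}$, Bettin and Chandee [BC] save $X^{1/20}A^{3/20}$ and Pascadi [P] saves $X^{1/12}A^{1/3}$. Our saving is the largest of these once $A>X^{1/202}$.

Theorem 2 and [BCR, Theorem 2] already give $\theta<303/556=0.5449\ldots$. To reach $6/11$ we use the fact that the numerators arising from $I$ have a smooth factor.

**Theorem 3.** *Let $X^{1/7}\le L\le X^{1/6}$, and let $H,K\ge1$ with $HK\le L$. Suppose that*
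$$\nu_a=K^{-1/2}\sum_{hk=a}\lambda_hU(k/K),\tag{1}$$
*where $\lambda$ is supported on $1\le h\le H$, and $U$ is smooth and supported in $[\frac18,1]$. For every $\varepsilon>0$ there is $B=B(\varepsilon)$ such that*
$$S\ll_\varepsilon\|\alpha\|\|\beta\|\|\lambda\|\|U\|_{C^B}\frac{X^{1+\varepsilon}}{L^{1/2}}\bigg(1+\frac{YL^{11/2}}{X^2}\Big(\frac{Y^2}{KL^7}\Big)^{7/64}\bigg)^{1/4}.$$

### Method and credit

We use the amplification method of Duke, Friedlander and Iwaniec [DFI], refined in [BC], with the second Cauchy–Schwarz inequality arranged as in [P]. Pascadi remarks in a footnote to [P, §1.3] that one could try to keep the numerators inside the spectral estimate and save up to $A^{1/2}$, but does not pursue this.

We achieve that saving by writing the amplified sum as a matrix coefficient of a congruence representation. The spectral tool, Lemma 4, is a simple variant, for positive kernels, of the method of Grimmelt and Merikoski [GM]. Step 3 of Proposition 8 is the counterpart of the large sieve with level averaging in [P].

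Two further arguments remove the loss from exceptional eigenvalues in the range of Theorem 1.

1. The matrix coefficients attached to different complementary divisors have almost disjoint supports. This removes those divisors from the level in the exceptional spectrum (Proposition 8, Step 4).
2. For sequences of the form (1), the vectors attached to the amplifier primes come from rationals of small height. Young's large sieve for rationals then controls them (Lemma 5).

### Quoted results

Besides standard facts, we use the reduction of $I$ to trilinear forms from [BCR], stated in §6, and the following two theorems.

**(KS)** (Kim–Sarnak [KS].) Put $\vartheta=7/64$. For every $q$, the spectrum of the Laplacian on the functions of mean zero in $L^2(\Gamma(q)\backslash\mathbb H)$ lies in $[\frac14-\vartheta^2,\infty)$.

**(Y)** (Young [Y, Corollary 1.4], in dual form.) Let $\chi$ run over the primitive characters of conductor at most $Q$. Let $r_1/r_2$ run over the nonzero reduced fractions with $|r_1|\le Z$ and $1\le r_2\le Z$. Then
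$$\sum_{r_1/r_2}\Big|\sum_\chi z_\chi\chi(r_1)\overline\chi(r_2)\Big|^2\ll_\varepsilon(Q^2+Z^2)^{1+\varepsilon}\sum_\chi|z_\chi|^2.$$

### Notation

In §§3–5, $L$ is large, and $F\lessapprox G$ means $F\ll_\varepsilon L^\varepsilon G$ for every $\varepsilon>0$. The implied constant may depend on bounds for $O_\varepsilon(1)$ derivatives of the weights $U$.

We write $\Gamma=\mathrm{PSL}_2(\mathbb Z)$ and $\mathsf T=\left(\begin{smallmatrix}1&1\\0&1\end{smallmatrix}\right)$. A matrix $\gamma$ has entries $\gamma_{ij}$ and Frobenius norm $\|\gamma\|$. For a finite set $\Omega$, $\mathbb C[\Omega]$ is the space of functions on $\Omega$, with orthonormal basis $(\delta_x)_{x\in\Omega}$. A permutation $\gamma$ of $\Omega$ acts by $\gamma\delta_x=\delta_{\gamma x}$.

## 2. A mean value inequality for matrix coefficients

Let $\mu$ be hyperbolic area on $\mathbb H$, and put $\rho(z,z')=\exp\operatorname{dist}(z,z')$. Then
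$$\rho+\rho^{-1}=2+\frac{|z-z'|^2}{\Im z\,\Im z'},\qquad\rho(\gamma i,i)\asymp\|\gamma\|^2.$$
For $Z\ge2$, a ball $\{\rho\le Z\}$ has area $\asymp Z$. Each ball of radius $1$ contains $\gamma i$ for $O(1)$ elements $\gamma\in\Gamma$, so $\#\{\gamma:\|\gamma\|\le Z\}\ll Z^2$.

If $\rho(x+iy,i)\le Z$, then $Z^{-1}\le y\le Z$ and $|x|\le\sqrt{Zy}$. Hence
$$\int_{\rho(z,i)\le Z}(\Im z)^\sigma d\mu\ll\begin{cases}Z^{1/2}\log Z,&\sigma=\frac12,\\ Z^{1/2+\vartheta},&|\sigma-\frac12|\le\vartheta.\end{cases}\tag{2}$$

Let $\mathcal K_Z$ be the integral operator with kernel $\kappa_Z=1_{\rho\le Z}$. On eigenfunctions with eigenvalue $s(1-s)$ it acts by the scalar $\int_{\rho(z,i)\le Z}(\Im z)^sd\mu$; see [I, §1.8]. By (KS), (2) and the spectral theorem,
$$\|\mathcal K_Z\|\ll Z^{1/2+\vartheta}\quad\text{on the functions of mean zero in }L^2(\Gamma(q)\backslash\mathbb H),\tag{3}$$
uniformly in $q$.

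We also have
$$\kappa_Z*\kappa_Z\ll Z\rho^{-1/2}1_{\rho\le Z^2}.\tag{4}$$
Indeed, if $z_0$ is the midpoint of $z$ and $z'$, then
$$\cosh\operatorname{dist}(p,z)+\cosh\operatorname{dist}(p,z')=2\cosh\big(\tfrac12\operatorname{dist}(z,z')\big)\cosh\operatorname{dist}(p,z_0).$$
So the intersection of the two balls lies in a ball about $z_0$ of area $O(Z\rho(z,z')^{-1/2})$.

Let $V$ be a finite-dimensional unitary representation of $\Gamma$ that is trivial on some $\Gamma(q)$. Write $\mathbb E_\gamma$ for the average over $\mathrm{SL}_2(\mathbb Z/q\mathbb Z)$. A *field* $\mathbf v=(v,\omega)$ consists of a finite, compactly supported positive measure $\omega$ on $\mathbb H$ and a continuous map $v:\operatorname{supp}\omega\to V$. For fields $\mathbf v=(v,\omega)$ and $\mathbf w=(w,\omega')$, put
$$[\mathbf v,\mathbf w;\kappa]=\sum_{\gamma\in\Gamma}\iint\kappa(\gamma z,z')\,|\langle\gamma v(z),w(z')\rangle|^2\,d\omega(z)\,d\omega'(z'),$$
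$$\mathcal N(\mathbf v;Z)=[\mathbf v,\mathbf v;\rho^{-1/2}1_{\rho\le Z^2}],\qquad\mathcal M(\mathbf v,\mathbf w)=\iint\mathbb E_\gamma|\langle\gamma v(z),w(z')\rangle|^2\,d\omega\,d\omega'.$$

**Lemma 4.** *For $R,Z_1,Z_2\ge3$ we have, with an absolute implied constant,*
$$[\mathbf v,\mathbf w;\kappa_R]\ll R\,\mathcal M(\mathbf v,\mathbf w)+R^{1/2}\Big(1+\frac R{Z_1Z_2}\Big)^\vartheta\mathcal N(\mathbf v;Z_1)^{1/2}\mathcal N(\mathbf w;Z_2)^{1/2}.$$

*Proof.* Since $\mathcal N$ increases with $Z$, we may assume $Z_1Z_2\le9R$. Put $Z_0=e^5R/(Z_1Z_2)>e^2$ and $\kappa=\kappa_{Z_1}*\kappa_{Z_0}*\kappa_{Z_2}$.

If $\rho(z,z')\le R$, there are points $p_1,p_2$ on the geodesic from $z$ to $z'$ with
$$\rho(z,p_1)\le Z_1/e,\qquad\rho(p_1,p_2)\le Z_0/e^2,\qquad\rho(p_2,z')\le Z_2/e.$$
Integrating over the unit balls about $p_1$ and $p_2$ shows that $\kappa(z,z')\gg1$. It therefore suffices to bound $[\mathbf v,\mathbf w;\kappa]$.

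Consider the Hilbert space of functions $F:\mathbb H\to V\otimes\overline V$ with $F(\gamma p)=\gamma F(p)$ that are square-integrable on $\Gamma\backslash\mathbb H$. It contains
$$F_1(p)=\sum_{\gamma\in\Gamma}\int\kappa_{Z_1}(p,\gamma z)\,\gamma v(z)\otimes\overline{\gamma v(z)}\,d\omega(z).$$
Define $F_2$ in the same way from $\mathbf w$ and $Z_2$. Unfolding and (4) give
$$[\mathbf v,\mathbf w;\kappa]=\langle\mathcal K_{Z_0}F_1,F_2\rangle,\qquad\|F_1\|^2\ll Z_1\mathcal N(\mathbf v;Z_1),\qquad\|F_2\|^2\ll Z_2\mathcal N(\mathbf w;Z_2).$$

By unfolding again, the projection of $F_1$ onto the constant functions is
$$\frac3\pi\,\mu\{\rho\le Z_1\}\int\mathbb E_\gamma\,\gamma v(z)\otimes\overline{\gamma v(z)}\,d\omega(z),$$
and similarly for $F_2$. These projections contribute $O(Z_0Z_1Z_2\,\mathcal M(\mathbf v,\mathbf w))$.

On the orthogonal complement of the constants, each coordinate is a function of mean zero on $\Gamma(q)\backslash\mathbb H$. By (3), the remaining contribution is $O(Z_0^{1/2+\vartheta}\|F_1\|\|F_2\|)$. ∎

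## 3. The amplifier primes

Fix $H,K\ge1$ with $HK\le L$. Call $f(x)=\sum_a\nu_ae(ax)$ *admissible* if $\nu$ has the form (1), with $\|\lambda\|\le1$ and $U^{(j)}\ll_j1$. Then $\nu$ is supported on $[1,L]$, and $\|\nu\|\lessapprox1$ by the divisor bound. If $f$ is admissible, so is $f'/(2\pi L)$.

Let $\mathcal L$ be the set of primes in $(L,1.01L]$. The letters $\ell,\ell_1,\ell_2$ always denote elements of $\mathcal L$. For $t\in\mathbb R$ define $w^f_\ell(t)\in V_\ell:=\mathbb C[\mathbb P^1(\mathbb F_\ell)]$ by
$$w^f_\ell(t)(j)=\ell^{-1/2}f\Big(\frac{j-t}\ell\Big)\quad(j\in\mathbb F_\ell),\qquad w^f_\ell(t)(\infty)=0.$$
The frequencies of $f$ lie in $[1,\ell)$. Hence this vector has norm $\|\nu\|$ and its coordinates sum to zero. Also $w^f_\ell(t+1)=\mathsf Tw^f_\ell(t)$.

**Lemma 5.** *Let $f$ be admissible, let $t,t'\in[0,1]$, and put $C_\ell(\gamma)=\langle\gamma w^f_\ell(t),w^f_\ell(t')\rangle$. For $2\le Z\ll K$,*
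$$\sum_{\|\gamma\|\le Z}\Big|\sum_\ell C_\ell(\gamma)\Big|\lessapprox LZ.$$

*Proof.* For $r\in\mathbb P^1(\mathbb Q)$, let $|r|$ be the length of a primitive integer vector representing $r$.

*Step 1: an operator bound.* For finitely supported functions $\Lambda,G$ on $\mathbb P^1(\mathbb Q)$ we claim that
$$\sum_{\|\gamma\|\le Z}\sum_r|\Lambda(r)G(\gamma r)|\ll Z\log Z\,\|\Lambda\|\|G\|.\tag{5}$$
The set $\{\|\gamma\|\le Z\}$ is closed under inversion. By Schur's test with the weight $|r|^{-1}$, it suffices to show that $\sum_{\|\gamma\|\le Z}|r|/|\gamma r|\ll Z\log Z$.

Let $o\in\mathrm{SO}(2)$ have its first column in the direction of $r$. Then $|r|/|\gamma r|=(\Im\,o^{-1}\gamma^{-1}i)^{1/2}$. The points $o^{-1}\gamma^{-1}i$ satisfy $\rho(\cdot,i)\ll Z^2$, and each unit ball contains $O(1)$ of them. Comparing the sum with the integral (2) proves (5).

*Step 2: the second vector.* For $s\in[L,1.01L]$ put $G_s(r)=\sum_{\ell>s}w^f_\ell(t')(r\bmod\ell)$. We claim that
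$$\sum_{|r|\le P}|G_s(r)|^2\lessapprox P^2\qquad(L\le P\le L^2).\tag{6}$$
The points $r=0,\infty$ contribute $\lessapprox L^2$.

For other $r=r_1/r_2$, expand $w=w^f_\ell(t')$ in multiplicative characters on $\mathbb F_\ell^\times$. Since its coordinates sum to zero,
$$w(r\bmod\ell)=\sum_{\substack{\chi\bmod\ell\\\chi\ne\chi_0}}z_\chi\chi(r_1)\overline\chi(r_2)+w(0)\Big(1_{\ell\mid r_1}-\frac{1_{\ell\nmid r_1r_2}}{\ell-1}\Big),\qquad\sum_{\chi\bmod \ell}|z_\chi|^2\le\frac{\|\nu\|^2}{\ell-1}.$$
The second term, summed over $\ell$, is $\lessapprox1$. Applying (Y) to the sum of the first terms gives (6).

*Step 3: the first vector.* Poisson summation in the variable $k$ of (1) gives
$$w^f_\ell(t)=\Big(\frac K\ell\Big)^{1/2}\sum_{h\le H}\sum_{b\in\mathbb Z}\lambda_h\,\widehat U\Big(\frac{K(ht-b)}\ell\Big)\,\delta_{b/h\bmod\ell}.$$
Put $J=L^{1+\varepsilon}/K$, so that $J\ge L^\varepsilon H$. The terms with $|b|>J$ contribute $O(L^{-10})$. For real $s\in[L,1.01L]$ define
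$$\Lambda_s(r)=\Big(\frac Ks\Big)^{1/2}\sum_{\substack{h\le H,\ |b|\le J\\b/h=r}}\lambda_h\,\widehat U\Big(\frac{K(ht-b)}s\Big).$$
This function is supported on $|r|\le2J$.

Given $h,h'\le H$, the equation $b/h=b'/h'$ has at most $3J(h,h')/\sqrt{hh'}$ solutions with $|b|,|b'|\le J$. Therefore
$$\|\Lambda_s\|^2+L^2\|\partial_s\Lambda_s\|^2\ll L^\varepsilon\sum_{h,h'}|\lambda_h\lambda_{h'}|\frac{(h,h')}{\sqrt{hh'}}\le L^\varepsilon\sum_c\Big(\sum_n\frac{|\lambda_{cn}|}{\sqrt n}\Big)^2\ll L^{2\varepsilon},$$
by Cauchy–Schwarz and the divisor bound.

Reduction modulo $\ell$ commutes with the action of $\Gamma$. So partial summation in $\ell$ gives
$$\sum_\ell C_\ell(\gamma)=\sum_r\Lambda_L(r)\overline{G_L(\gamma r)}+\int_L^{1.01L}\sum_r\partial_s\Lambda_s(r)\overline{G_s(\gamma r)}\,ds+O(L^{-5}).$$
Only points with $|\gamma r|\le2ZJ\ll L^{1+\varepsilon}$ occur. The lemma now follows from (5) and (6). ∎

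Fix two admissible functions $f_1,f_2$, and put
$$W(t)=\bigoplus_{\ell_1\ne\ell_2}w^{f_1}_{\ell_1}(t)\otimes\overline{w^{f_2}_{\ell_2}(t)}\ \in\ \mathcal V:=\bigoplus_{\ell_1\ne\ell_2}V_{\ell_1}\otimes V_{\ell_2}.$$
Then $\|W(t)\|^2\lessapprox L^2$ and $W(t+1)=\mathsf TW(t)$. Let $\mathbf W$ be the field $t+i\mapsto W(t)$, for $0\le t\le1$, with measure $dt$.

**Proposition 6.** *For $3\le E\le L^{10}$ we have $\mathcal N(\mathbf W;E)\lessapprox E+L^4(1+E/K)^{2\vartheta}$.*

*Proof.* Let $C^{(1)}_\ell$ and $C^{(2)}_\ell$ be the coefficients of Lemma 5 for $f_1$ and $f_2$. Then
$$Q(\gamma):=\langle\gamma W(t),W(t')\rangle=\sum_{\ell_1\ne\ell_2}C^{(1)}_{\ell_1}(\gamma)\overline{C^{(2)}_{\ell_2}(\gamma)}.$$
Each coefficient is $\lessapprox1$. Hence $|Q|\lessapprox L^2$, and also $|Q|\lessapprox L|\sum_\ell C^{(1)}_\ell|+L$. Multiplying these bounds gives
$$|Q|^2\lessapprox L^3\Big|\sum_\ell C^{(1)}_\ell\Big|+L^3.$$
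Since $\rho(\gamma(t+i),t'+i)\asymp\|\gamma\|^2$, Lemma 5 and a dyadic decomposition yield
$$\mathcal N(\mathbf W;3K)\lessapprox L^4+L^3K\ll L^4.$$

Under $\mathbb E_\gamma$, the reductions of $\gamma$ modulo distinct primes are independent. The functions of sum zero in $V_\ell$ form an irreducible representation of dimension $\ell$, because the action on $\mathbb P^1(\mathbb F_\ell)$ is doubly transitive. Schur orthogonality gives $\mathbb E_\gamma C^{(i)}_\ell=0$ and $\mathbb E_\gamma|C^{(i)}_\ell|^2\lessapprox1/\ell$. Terms of $Q$ with different sets $\{\ell_1,\ell_2\}$ are thus orthogonal, and $\mathcal M(\mathbf W,\mathbf W)\lessapprox1$.

Lemma 4 with $Z_1=Z_2=3K$ now gives
$$R^{-1/2}[\mathbf W,\mathbf W;\kappa_R]\lessapprox R^{1/2}+L^4(1+R/K^2)^\vartheta.$$
Sum this over dyadic $R\ll E^2$. ∎

## 4. The complementary divisor

Fix an integer $g\ge1$ and a real number $D\ge1$ with $gD\le L$. In this section $d$ runs over the integers with $D\le d<2D$ and $gd\le L$. We write $\tau=(d,\ell_1,\ell_2)$, where $\ell_1\ne\ell_2$.

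For $j\in\mathbb Z$ put
$$\eta_j=\eta_{d,j}=\begin{pmatrix}g&j\\0&d\end{pmatrix},\qquad\text{so that}\qquad\eta_j\mathsf T=\eta_{j+g},\quad\mathsf T\eta_j=\eta_{j+d}.\tag{7}$$
This matrix is invertible modulo each $\ell$, so it acts unitarily on $\mathcal V$. As a Möbius map, $\eta_j^{-1}z=(dz-j)/g$.

Let $\mathcal S_n$ be the set of sublattices of $\mathbb Z^2$ of index $n$. The group $\Gamma$ permutes $\mathcal S_n$, and $\Gamma(n)$ acts trivially. For $x\in\mathbb R$ define
$$\widetilde W(x)=\bigoplus_d\sum_{j\bmod g}\delta_{\eta_j\mathbb Z^2}\otimes\eta_jW(\eta_j^{-1}x)\ \in\ \bigoplus_d\mathbb C[\mathcal S_{gd}]\otimes\mathcal V.$$
By (7), the summand depends only on $j\bmod g$, and $\widetilde W(x+1)=\mathsf T\widetilde W(x)$. The lattices $\eta_j\mathbb Z^2$ are distinct for distinct $j\bmod g$. Hence $\|\widetilde W(x)\|^2\lessapprox gDL^2$.

A primitive vector $\xi\in\mathbb Z^2$ lies in exactly one lattice of $\mathcal S_{gd}$, namely $\mathbb Z\xi+gd\mathbb Z^2$. In the summand indexed by $\tau$, put
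$$\delta_{\tau,\xi}=\delta_{\mathbb Z\xi+gd\mathbb Z^2}\otimes\delta_{\xi\bmod\ell_1}\otimes\delta_{\xi\bmod\ell_2}.$$
Then $\gamma\delta_{\tau,\xi}=\delta_{\tau,\gamma\xi}$. Finally, set
$$\xi_\tau=\binom{\ell_2}{-\ell_1},\qquad\Phi_\tau(\gamma,x)=\langle\widetilde W(x),\gamma\delta_{\tau,\xi_\tau}\rangle.$$

The next lemma relates these matrix coefficients to Kloosterman fractions.

**Lemma 7.** *Let $\gamma=\left(\begin{smallmatrix}p_1&p_2\\u_1&u_2\end{smallmatrix}\right)\in\mathrm{SL}_2(\mathbb Z)$ with $u_1,u_2>0$, and put $m=(\ell_2u_1-\ell_1u_2)/d$. Then $\Phi_\tau(\gamma,x)=0$ unless $m$ is an integer coprime to $g\ell_1\ell_2$. In that case there is an integer $j^*$, independent of $x$, such that*
$$\Phi_\tau(\gamma,x)=\frac1{\sqrt{\ell_1\ell_2}}\,f_1\Big(\frac{j^*-dx}{g\ell_1}\Big)\overline{f_2\Big(\frac{j^*-dx}{g\ell_2}\Big)}$$
*and*
$$\frac{j^*-dp_i/u_i}{g\ell_i}\equiv\frac{\overline m}{gu_i}\pmod1\qquad(i=1,2).$$

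*Proof.* We have $\gamma\xi_\tau=\binom p{dm}$ with $p=\ell_2p_1-\ell_1p_2$. This vector lies in $\eta_j\mathbb Z^2$ if and only if $m\in\mathbb Z$ and $p=gp'+jm$ for some $p'\in\mathbb Z$. For integral $m$ we have $(p,m)=1$, so such a $j$ exists if and only if $(m,g)=1$.

In that case $\eta_j^{-1}\gamma\xi_\tau=\binom{p'}m$. If $\ell_i\mid m$, this is the point $\infty$ modulo $\ell_i$, and $\Phi_\tau=0$. Otherwise the first formula holds with $j^*=j+gp'm'$, where $mm'\equiv1\pmod{\ell_1\ell_2}$.

We have $j^*m\equiv p\pmod{g\ell_1\ell_2}$. Also $pu_i-dmp_i=\ell_i$, because $\det\gamma=1$. Hence
$$(j^*u_i-dp_i)m\equiv\ell_i\pmod{g\ell_iu_i}.$$
So $(j^*u_i-dp_i)/\ell_i$ is an integer, and it is an inverse of $m$ modulo $gu_i$. ∎

**Proposition 8.** *Let $L^4\le N\le2L^7$ and $c_\tau\ll1$, and put $F_\gamma(x)=\sum_\tau c_\tau\Phi_\tau(\gamma,x)$. For each coprime pair $(u_1,u_2)$ choose $\gamma$ as in Lemma 7. Then*
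$$\sum_{\substack{N\le gu_1,\,gu_2\le2N\\(u_1,u_2)=1}}|F_\gamma(p_1/u_1)|^2\lessapprox\mathcal R:=N^2+NL^6+NL^{11/2}\Big(\frac{N^2}{KL^7}\Big)^\vartheta.$$

*Proof.* **Step 1: reduction to Lemma 4.** Put $y=g/D$ and $v=\sum_\tau\overline{c_\tau}\,\delta_{\tau,\xi_\tau}$, so that $F_\gamma(x)=\langle\widetilde W(x),\gamma v\rangle$. We use two fields:

- $\mathbf v$ has the value $v$ at $i$, with a unit point mass there.
- $\widetilde{\mathbf W}$ is $x+iy\mapsto\widetilde W(x)$, for $0\le x\le1$, with measure $dx/y$.

Sobolev's inequality gives
$$|F_\gamma(p_1/u_1)|^2\ll\int_{|x-p_1/u_1|\le y}\big(|F_\gamma(x)|^2+|yF'_\gamma(x)|^2\big)\frac{dx}y.$$
By Lemma 7, $yF'_\gamma$ is a sum of two functions of the same form as $F_\gamma$. In each, one $f_i$ is replaced by $f_i'/(2\pi L)$, and $c_\tau$ by $-2\pi c_\tau dL/(D\ell_i)\ll1$. So it suffices to treat the integral of $|F_\gamma|^2$.

We have $|\gamma i-p_1/u_1|\ll(g/N)^2$ and $\Im\gamma i\asymp(g/N)^2\le y$. Thus, in the range of integration,
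$$\rho(\gamma i,x+iy)\le R:=\frac{C_0N^2}{gD}$$
for an absolute constant $C_0$.

Distinct pairs $(u_1,u_2)$ give distinct cosets $\langle\mathsf T\rangle\gamma$, and $F_{\mathsf T\gamma}(x+1)=F_\gamma(x)$. The sum of the integrals is therefore at most $[\mathbf v,\widetilde{\mathbf W};\kappa_R]$. We apply Lemma 4 with
$$Z_1=L^6,\qquad Z_2=E:=3+R/L^6.$$

**Step 2: the mean.** Condition on $\gamma$ modulo the least common multiple of the numbers $gd$. This modulus is coprime to every $\ell$. The conditioning determines, for each $\tau$, whether $\gamma\xi_\tau$ lies in some $\eta_j\mathbb Z^2$, and for which $j\bmod g$. A necessary condition is that $d$ divides the second coordinate $(\gamma\xi_\tau)_2$.

When $\gamma\xi_\tau$ does lie in such a lattice, $\Phi_\tau(\gamma,x)$ is a function of $\gamma\bmod\ell_1$ times a function of $\gamma\bmod\ell_2$. Each factor has mean zero and mean square $\lessapprox1/L$. Terms with different sets $\{\ell_1,\ell_2\}$ are thus conditionally orthogonal. Hence
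$$\mathbb E_\gamma|F_\gamma(x)|^2\lessapprox L^{-2}\sum_{\ell_1\ne\ell_2}\mathbb E_\gamma\Big(\sum_d1_{d\mid(\gamma\xi_\tau)_2}\Big)^2\ll\sum_{d,d'}\frac1{[d,d']}\lessapprox1.$$
Here we used $|\mathbb P^1(\mathbb Z/n\mathbb Z)|\ge n$. It follows that
$$R\,\mathcal M(\mathbf v,\widetilde{\mathbf W})\lessapprox R/y\ll N^2.\tag{8}$$

**Step 3: the field $\mathbf v$.** If $\gamma$ fixes $\delta_{\tau,\xi_\tau}$, then $d\ell_1\ell_2$ divides
$$\det(\xi_\tau,\gamma\xi_\tau)=\gamma_{21}\ell_2^2+(\gamma_{11}-\gamma_{22})\ell_1\ell_2-\gamma_{12}\ell_1^2.$$
In particular $\ell_1\mid\gamma_{21}$ and $\ell_2\mid\gamma_{12}$. Let $n(\gamma)$ be the number of $\tau$ with this property, so that $\langle\gamma v,v\rangle\ll n(\gamma)$. For $\|\gamma\|\ll L^6$ there are three cases.

- If $\gamma=1$, then $n(\gamma)\le L^3$.
- If $|\operatorname{tr}\gamma|\ne2$, then $\gamma$ has no rational eigenvector. So $\gamma_{12}$, $\gamma_{21}$ and the determinant above are nonzero, and $n(\gamma)\lessapprox1$.
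- If $\gamma$ is parabolic, then $n(\gamma)\lessapprox L$. Indeed, if $\gamma_{12}\gamma_{21}\ne0$ there are $O(1)$ pairs $(\ell_1,\ell_2)$. If $\gamma_{21}=0$, then $d\ell_2\mid\gamma_{12}\ne0$. The case $\gamma_{12}=0$ is symmetric.

A matrix of trace $2$ satisfies $\gamma_{12}\gamma_{21}=-(\gamma_{11}-1)^2$. So there are $O(Z^{1+\varepsilon})$ parabolic elements of norm at most $Z$. Altogether,
$$\mathcal N(\mathbf v;L^6)\ll\sum_{\|\gamma\|\ll L^6}\frac{n(\gamma)^2}{\|\gamma\|}\lessapprox L^6.\tag{9}$$

**Step 4: the field $\widetilde{\mathbf W}$.** We claim that
$$\mathcal N(\widetilde{\mathbf W};E)\lessapprox gD^3L^4+gD^2\,\mathcal N(\mathbf W;2E).\tag{10}$$

The elements $\gamma\in\langle\mathsf T\rangle$ contribute
$$\lessapprox(gDL^2)^2\,y^{-2}\int_{|x|\ll yE}\frac{dx}{1+|x|/y}\lessapprox gD^3L^4.$$

Now let $\gamma_{21}\ne0$. The condition $\rho(\gamma(x+iy),x'+iy)\le E^2$ forces $|\gamma_{21}|y\le E$. From the definition of $\widetilde W$,
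$$\langle\gamma\widetilde W(x),\widetilde W(x')\rangle=\sum_d\sum_{\substack{0\le j,j'<g\\ \gamma':=\eta_{j'}^{-1}\gamma\eta_j\in\Gamma}}\langle\gamma'W(t),W(t')\rangle,\qquad t=\eta_j^{-1}x,\quad t'=\eta_{j'}^{-1}x'.$$
The lower left entry of $\gamma'$ is $g\gamma_{21}/d$, so $d\mid g\gamma_{21}$. Moreover, $d$ and $j$ determine $j'$. The sum therefore has $\lessapprox g$ terms. By Cauchy–Schwarz, its squared modulus is $\lessapprox g$ times the sum of the squared moduli of its terms.

We have $\eta_j^{-1}(x+iy)=t+id/D$, with $1\le d/D<2$. So $\rho(\gamma(x+iy),x'+iy)$ and $\rho(\gamma'(t+i),t'+i)$ differ by a factor of at most $4$. The measure $dx/y$ is $D/d$ times Lebesgue measure in $t$. With $\kappa=\rho^{-1/2}1_{\rho\le4E^2}$, put
$$\Theta_d(t,j;t',j')=\sum_{\gamma'\in\Gamma\cap\eta_{j'}^{-1}\Gamma\eta_j}\kappa(\gamma'(t+i),t'+i)\,|\langle\gamma'W(t),W(t')\rangle|^2.$$
Give $\mathbb R\times\mathbb Z$ the product of Lebesgue measure and counting measure. The elements with $\gamma_{21}\ne0$ then contribute
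$$\lessapprox g\sum_d\iint_{\mathcal F_d\times\mathcal F_d}\Theta_d,\qquad\mathcal F_d=\{(t,j):0\le\eta_jt<1,\ 0\le j<g\}.$$

By (7) and the relation $W(t+1)=\mathsf TW(t)$, the function $\Theta_d$ is invariant in each pair of variables under
$$(t,j)\mapsto(t,j+d)\qquad\text{and}\qquad(t,j)\mapsto(t-1,j+g).$$
The first map increases $\eta_jt$ by $1$, and the second preserves it. So $\mathcal F_d$ is a fundamental domain for the group they generate. Another fundamental domain is $\{0\le t<1,\ 0\le j<d\}$, and we integrate over that one instead.

Given $\gamma'\in\Gamma$ and $j$, there is at most one $j'\in[0,d)$ with $\eta_{j'}\gamma'\eta_j^{-1}\in\Gamma$. This is because
$$\eta_{j'}\eta_{j''}^{-1}=\begin{pmatrix}1&(j'-j'')/d\\0&1\end{pmatrix}.$$
Each $\gamma'$ is therefore counted at most $d$ times, and $\iint\Theta_d\le d\,\mathcal N(\mathbf W;2E)$. Summing over $d$ proves (10).

**Step 5: conclusion.** By (10) and Proposition 6,
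$$R\,\mathcal N(\widetilde{\mathbf W};E)\lessapprox N^2\big(D^2L^4+DE+DL^4(1+E/K)^{2\vartheta}\big).$$
We have $D\le L$, $E\ll1+N^2/(DL^6)$ and $2\vartheta<1$. So the right side is
$$\ll N^2\bigg(L^6+\frac{N^2}{L^6}+L^5\Big(\frac{N^2}{KL^7}\Big)^{2\vartheta}\bigg).$$
Since $R\le Z_1Z_2$, Lemma 4 together with (8) and (9) gives $[\mathbf v,\widetilde{\mathbf W};\kappa_R]\lessapprox\mathcal R$. ∎

## 5. Proofs of Theorems 3 and 2

### Preliminary reductions

Normalize $\|\alpha\|=\|\beta\|=\|\lambda\|=\|U\|_{C^B}=1$, and put $f(x)=\sum_a\nu_ae(ax)$. Then $f\lessapprox L^{1/2}$ and $f'\lessapprox L^{3/2}$. We may assume that $X$ is large.

The reciprocity law $\overline m/n+\overline n/m\equiv1/(mn)\pmod1$ interchanges $m$ and $n$, with an error $\lessapprox L^{3/2}(MN)^{-1/2}\le1$. Complex conjugation changes the sign in the phase. So we may assume that $M=X$ and that the sign is $+$.

If $N\le M/L^2$, then trivially $|S|^2\lessapprox MNL\le M^2/L$, which suffices. Otherwise we split the range of $n$ into $O(1)$ pieces and rename $N$. We may then assume that $\beta$ is supported on $[N,1.01N]$, where $N\asymp Y$ and $L^4\le N\le2M$.

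### Amplification

Put $z_{m,n}=1_{(m,n)=1}\beta_nf(\overline m/n)$. Fix a smooth $\psi\ge0$ supported in $[\frac12,3]$, with $\psi\ge1$ on $[1,2]$. Parseval's identity modulo $n$ gives
$$\sum_{m\le3M}\sum_n|z_{m,n}|^2\ll M\|\nu\|^2\lessapprox M.\tag{11}$$

For $m\asymp M$ let $\mathcal L_m=\{\ell\in\mathcal L:\ell\nmid m\}$, so that $|\mathcal L_m|\gg L/\log L$. Cauchy–Schwarz in $r$ gives
$$|\mathcal L_m|^2\Big|\sum_nz_{m,n}\Big|^2=\Big|\sum_{r\bmod m}\ \sum_{\substack{\ell\in\mathcal L_m,\ n\\n\equiv r\ell\ (m)}}z_{m,n}\Big|^2\le m\,\Sigma_m,$$
where
$$\Sigma_m=\sum_{\ell_1,\ell_2\in\mathcal L_m}\ \sum_{\ell_2n_1\equiv\ell_1n_2\ (m)}z_{m,n_1}\overline{z_{m,n_2}}\ \ge0.$$
By Cauchy–Schwarz in $m$, we get $|S|^2\lessapprox ML^{-2}\sum_m\psi(m/M)\Sigma_m$.

For a given $n_1$, the equation $\ell_2n_1=\ell_1n_2$ has $O(L)$ solutions, since it forces $\ell_1=\ell_2$ or $\ell_1\mid n_1$. The same holds for a given $n_2$. By (11), these terms contribute $\lessapprox LM$ to the sum over $m$. By symmetry,
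$$|S|^2\lessapprox\frac M{L^2}\big(LM+|\mathcal O|\big),\tag{12}$$
where $\mathcal O$ is the part of $\sum_m\psi(m/M)\Sigma_m$ with $\ell_2n_1>\ell_1n_2$.

In $\mathcal O$ we have $\ell_1\ne\ell_2$. Otherwise $m$ would divide $n_1-n_2$, although $0<|n_1-n_2|<m$.

### Switching divisors

Write $g=(n_1,n_2)$ and $n_i=gu_i$. Since $(m,g)=1$, the congruence becomes
$$\ell_2u_1-\ell_1u_2=dm,\qquad d\ge1.$$
As $gdm\le0.0201LN$ and $m\ge M/2$, we have $gd\le LN/(20M)<L$. Given this equation and $(u_1,u_2)=1$, the condition $(m,n_1n_2\ell_1\ell_2)=1$ is equivalent to $(m,g\ell_1\ell_2)=1$.

Split $d$ into ranges $[D,2D)$, with $D$ a power of $2$. Apply Lemma 7 with $f_1=f_2=f$. Since $p_1/u_1-p_2/u_2=1/(u_1u_2)$, it gives
$$f(\overline m/n_1)\overline{f(\overline m/n_2)}=\sqrt{\ell_1\ell_2}\,\Phi_\tau(\gamma,p_1/u_1)+O(L^{2+\varepsilon}N^{-2}).$$
For each pair $(n_1,n_2)$ there are $\lessapprox L^2$ terms, by the divisor bound. The total error is thus $\lessapprox L^4/N\le1$.

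By Lemma 7, $\Phi_\tau$ vanishes when $m$ is not an integer coprime to $g\ell_1\ell_2$. Therefore
$$\mathcal O=\sum_{g,D}\sum_{(u_1,u_2)=1}\beta_{gu_1}\overline{\beta_{gu_2}}\sum_\tau\psi\Big(\frac{\ell_2u_1-\ell_1u_2}{dM}\Big)\sqrt{\ell_1\ell_2}\,\Phi_\tau(\gamma,p_1/u_1)+O(L^\varepsilon).$$

### Separating the variables

Only pairs $(g,D)$ with $gD\le L$ and $P:=LN/(gDM)\ge1$ contribute. Put
$$s_1=\log\frac{\ell_1gu_2D}{LNd}\in[-1,1],\qquad s_2=P\log\frac{\ell_2u_1}{\ell_1u_2}.$$
Fix $\psi_0\in C_c^\infty(\mathbb R)$ equal to $1$ on $[-1,1]$. The weight $\psi(\cdot)$ in $\mathcal O$ equals
$$\Psi(s_1,s_2)=\psi_0(s_1)\,\psi\big(Pe^{s_1}(e^{s_2/P}-1)\big).$$
Uniformly for $P\ge1$, the function $\Psi$ has bounded support and bounded derivatives of each order. Hence $\|\widehat\Psi\|_1\ll1$.

Each exponential $e(t_1s_1+t_2s_2)$ is a unimodular function of $\tau$ times a unimodular function of $(u_1,u_2)$. We apply Fourier inversion, then Cauchy–Schwarz in $(u_1,u_2)$, and then Proposition 8. This gives
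$$|\mathcal O|\lessapprox1+L\mathcal R^{1/2}\sum_{g,D}\sum_u|\beta_{gu}|^2\lessapprox L\mathcal R^{1/2}.$$

By (12), $|S|^2\lessapprox M^2L^{-1}(1+\mathcal R/M^2)^{1/2}$. Since $N^2+NL^6\ll M^2$, Theorem 3 follows. ∎

### Proof of Theorem 2

We may assume that $X$ is large. Take $K=2$, $H=X^{50/303}$, $L=2H$, $\lambda=\sqrt2\,\nu$, and a fixed $U$ with $U(\frac12)=1$. Since $U(1)=0$, the identity (1) holds. The bracket in Theorem 3 is $\ll1+X^{-50/64}L^{303/64}\ll1$. ∎

For the next section we record the case $L=X^{1/6}$ of Theorem 3. Suppose that $HK\le X^{1/6}$ and $K\ge H$. Using $Y\le X$ and $K\ge(HK)^{1/2}$, we obtain
$$S\ll\|\alpha\|\|\beta\|\|\lambda\|\|U\|_{C^B}X^{11/12+\varepsilon}\bigg(1+\frac YX\Big(\frac{X^{1/7}}{HK}\Big)^{7/128}\bigg)^{1/4}.\tag{13}$$

## 6. Proof of Theorem 1

The following reduction is proved in [BCR, §§3.1–3.3]. The sums $\mathcal A$ below are those called $\mathcal A^*_{M,N_1,N_2}$ in Case 3 of §3.2 there, with both signs of $h$ included and with $M$ renamed $N_0$.

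**Reduction** (Bettin–Chandee–Radziwiłł). *Let $\theta<1$, and let $\delta>0$ be small. Then*
$$I=I_0+2\sum_{d\le T^\theta}\sum_{N_0,N_1,N_2}\mathcal A+O\big(T^{O(\delta)}(T^{1/3}+T^\theta)\big).$$
*The inner sum is over $O(\log^3T)$ triples, with $\log N_i\ll\log T$ and $N_1,N_2\ll T^\theta$. With $x_0=dN_0/N_2$ and $y_0=dT/(N_0N_1)$,*
$$\mathcal A=\frac1d\sum_{(n_1,n_2)=1}b_{dn_1}\overline{b_{dn_2}}\,\psi_{N_1}(dn_1)\psi_{N_2}(dn_2)\sum_{\substack{0<|h|<T^\delta/x_0\\0<|\Delta|\le T^\delta/y_0}}e\Big(-\frac{h\Delta\overline{n_1}}{n_2}\Big)\,\Omega(h,\Delta,n_1,n_2),$$
$$\Omega=\int_0^\infty\!\!\int_0^\infty e\Big(-hx+\frac{\Delta y}{2\pi}\Big)\psi_{N_0}(xn_2)\,V_0\Big(\frac{2\pi x}y\Big)\phi\Big(\frac{xyn_1n_2}T\Big)\,dy\,dx.$$
*Here $\psi_Z$ is a smooth function supported in $[Z/2,3Z]$, with $\psi_Z^{(j)}\ll_jZ^{-j}$. The function $V_0$ is the weight in the approximate functional equation, and satisfies $u^jV_0^{(j)}(u)\ll_j1$.*

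### Bringing $\mathcal A$ into the form (1)

Apart from the exponential, the integrand of $\Omega$ has bounded derivatives of every order in $\log x$, $\log y$, $\log n_1$ and $\log n_2$. It is supported on $x\asymp x_0$, $y\asymp y_0$. Integration by parts shows that $\Omega$, and each of its derivatives in $\log|h|$, $\log|\Delta|$, $\log n_1$ and $\log n_2$, is
$$\ll_Cx_0y_0(1+|h|x_0+|\Delta|y_0)^{-C}\qquad\text{for every }C.$$

With a negligible error, we may therefore replace the sharp cutoffs on $h$ and $\Delta$ by smooth dyadic partitions of unity. We also fix the signs of $h$ and $\Delta$, and split $n_1$ and $n_2$ into $O(1)$ dyadic ranges. Let $X$ and $Y$ be the larger and the smaller of the two resulting sizes. Then $X\ll T^\theta$ and $x_0y_0\asymp T/(XY)$.

This leaves $O(\log^2T)$ pieces. In each, $|h|/H_1$ and $|\Delta|/H_2$ lie in $[\frac16,\frac23]$, where
$$H_1,H_2\ge1,\qquad H_1H_2\ll XYT^{2\delta-1}.$$

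Expand the localized weight in a Fourier series in the four rescaled variables. The coefficient of index $\mathbf n\in\mathbb Z^4$ is $\ll_Cx_0y_0(1+|\mathbf n|)^{-C}$. In the variables $|h|/H_1$ and $|\Delta|/H_2$, multiply the series by a fixed cutoff that equals $1$ on $[\frac16,\frac23]$ and is supported in $[\frac18,1]$.

Put $H=\min(H_1,H_2)$ and $K=\max(H_1,H_2)$. Each Fourier mode then gives $K^{1/2}$ times a sum $S$ in which $\nu$ has the form (1), with
$$\|\alpha\|\|\beta\|\ll T^\varepsilon(XY)^{1/2},\qquad\|\lambda\|\ll H^{1/2},\qquad\|U\|_{C^B}\ll(1+|\mathbf n|)^B.$$

### Applying the trilinear bound

We have
$$HK\ll X^2T^{2\delta-1}\ll X^{1/6}\,T^{2\delta-1+11\theta/6}.$$
Since $\theta<6/11$, this gives $HK\le X^{1/6}$ when $\delta$ is small and $T$ is large. So (13) applies. After summing over $\mathbf n$, each piece of $\mathcal A$ is
$$\ll\frac{T^{1+2\varepsilon}}{d\,(XY)^{1/2}}(HK)^{1/2}X^{11/12}\bigg(1+\frac YX\Big(\frac{X^{1/7}}{HK}\Big)^{7/128}\bigg)^{1/4}.$$

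This expression increases with $HK$. Inserting $HK\ll XYT^{2\delta-1}$ and using $Y\le X$, we bound it by
$$\ll d^{-1}T^{1/2+2\varepsilon+\delta}X^{11/12}\big(1+TX^{-13/7}\big)^{7/512}.$$
The last expression increases with $X$. Since $X\ll T^\theta$ and $\theta\ge7/13$, it is
$$\ll d^{-1}T^{1/2+11\theta/12+2\varepsilon+\delta}.$$

Summing over the pieces, over $N_0,N_1,N_2$ and over $d$ costs a power of $\log T$. The remaining terms $T^{1/3}$ and $T^\theta$ are smaller than $T^{1/2+11\theta/12}$. As $\varepsilon$ and $\delta$ are arbitrarily small, Theorem 1 follows. ∎

## References

[BCH] R. Balasubramanian, J. B. Conrey and D. R. Heath-Brown, *Asymptotic mean square of the product of the Riemann zeta-function and a Dirichlet polynomial*, J. Reine Angew. Math. 357 (1985), 161–181.

[BC] S. Bettin and V. Chandee, *Trilinear forms with Kloosterman fractions*, Adv. Math. 328 (2018); arXiv:1502.00769.

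[BCR] S. Bettin, V. Chandee and M. Radziwiłł, *The mean square of the product of the Riemann zeta function with Dirichlet polynomials*, J. Reine Angew. Math. 729 (2017); arXiv:1411.7764.

[DRZ] A. Dong, N. Robles and D. Zeindler, *Bilinear forms with Kloosterman fractions and applications*, arXiv:2601.00292 (revised version, 2026).

[DFI] W. Duke, J. Friedlander and H. Iwaniec, *Bilinear forms with Kloosterman fractions*, Invent. Math. 128 (1997), 23–43.

[GM] L. Grimmelt and J. Merikoski, *Weighted averages of $\mathrm{SL}_2(\mathbb R)$ automorphic kernel, Part I: non-oscillatory functions*, arXiv:2505.00489.

[I] H. Iwaniec, *Spectral Methods of Automorphic Forms*, 2nd ed., Amer. Math. Soc., 2002.

[KS] H. Kim and P. Sarnak, Appendix 2 to H. Kim, *Functoriality for the exterior square of $\mathrm{GL}_4$ and the symmetric fourth of $\mathrm{GL}_2$*, J. Amer. Math. Soc. 16 (2003), 139–183.

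[P] A. Pascadi, *Sums of Kloosterman fractions and applications*, arXiv:2611.34917 (2026).

[Y] M. P. Young, *The large sieve for self-dual Eisenstein series of varying levels*, Acta Arith. 214 (2024); arXiv:2208.03358.
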